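\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gibbs}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{Thouless--Anderson--Palmer equations at all sites\\ for mixed $p$-spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Thouless--Anderson--Palmer (TAP) equations for every mixed $p$-spin model on the hypercube, at every temperature and external field, and at all $N$ sites simultaneously. We partition the hypercube into $e^{O(\sqrt N)}$ clusters. Outside a set of vanishing Gibbs mass, each cluster has a concentrated overlap and satisfies all $N$ equations up to an error $N^{-1/4+\eps}$. We also show that every pure state of macroscopic mass, however it is chosen, satisfies the equations on average over the sites. Neither result assumes genericity or any property of the Parisi measure. For the Sherrington--Kirkpatrick model, the self-overlap of the clusters converges to the top of the support of the Parisi measure.
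\end{abstract}

\section{Introduction}

Thouless, Anderson and Palmer \cite{TAP} proposed that the local magnetizations of the Sherrington--Kirkpatrick (SK) model solve a closed system of equations, one for each site. Informally, the prediction is the following. Let $g_{ij}=g_{ji}$, $i<j$, be independent standard Gaussians, and give $\sigma\in\Sigma_N=\{-1,1\}^N$ a Gibbs weight proportional to
\[
\exp\Big(\frac{\beta}{\sqrt N}\sum_{i<j}g_{ij}\sigma_i\sigma_j+h\sum_i\sigma_i\Big).
\]
The Gibbs measure should then split into pure states $\gibbs{\cdot}_\alpha$, in each of which
\begin{equation}\label{eq:informal}
\gibbs{\sigma_i}_\alpha\approx\tanh\Big(\frac{\beta}{\sqrt N}\sum_{j\ne i}g_{ij}\gibbs{\sigma_j}_\alpha+h-\beta^2(1-q_*)\gibbs{\sigma_i}_\alpha\Big)\quad\text{for all }i\le N.
\end{equation}
Here $q_*$ is the largest point in the support of the Parisi measure.

At high temperature there is a single state. In that regime \eqref{eq:informal} was proved by Talagrand \cite{TalI}, whose result covers all sites at once, and by other methods in \cite{Cha,ABSY}. Bolthausen \cite{Bol} constructed asymptotic solutions by iteration.

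At low temperature, the first result is due to Auffinger and Jagannath \cite{AJ}; see also \cite{AJ2}. They treat generic mixed $p$-spin models whose Parisi measure has an atom at $q_*$. They prove the equation at one fixed site, in a form involving the mean local field, and record the statement for all sites as a prediction. Chen and Tang \cite{CT} removed the assumption on the atom and obtained the closed form of the equation, again for generic models and one site at a time. Both works rest on Panchenko's ultrametricity theorem \cite{Pan}. Neither gives a rate, and neither covers the SK model or the pure $p$-spin models. Aronow and Lopatto \cite{AL} recently proved ultrametricity for all even models, but this is again a limit theorem, and control of $N$ equations at once calls for an estimate. A separate line of work studies the TAP free energy, its near maximizers and its critical points \cite{CP,CPS,Bou,Pei}.

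In this paper we prove all $N$ equations, with a polynomial rate, for an arbitrary mixed $p$-spin model. Let
\[
\xi(t)=\sum_{p\ge2}\beta_p^2t^p,\qquad \sum_{p\geq2}2^p\beta_p^2<\infty .
\]
For $N\ge2$, let $H_N$ be the centered Gaussian process on $\Sigma_N$ with $\E H_N(\sigma^1)H_N(\sigma^2)=N\xi(R_{12})$, where $R_{12}=\sigma^1\cdot\sigma^2/N$. Fix $h\in\R$ and let $\mu=\mu_N$ be the probability measure proportional to $\exp(H_N(\sigma)+h\sum_i\sigma_i)$. We extend $H_N$ to $[-1,1]^N$ as a multilinear polynomial and call
\[
y_i(x)=\partial_iH_N(x)
\]
the \emph{local field} at site $i$. It does not depend on $x_i$. The SK model is the case $\xi(t)=\beta^2t^2/2$, where $y_i(x)=\beta N^{-1/2}\sum_{j\neq i}g_{ij}x_j$.

We write $\nu(F)=\int F\,d\nu$, and we use $|\cdot|$ for the Euclidean norm of a vector and the Hilbert--Schmidt norm of a matrix. For a probability measure $\nu$ on $\Sigma_N$, set
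\[
m(\nu)=\nu(\sigma),\qquad q(\nu)=\frac{|m(\nu)|^2}{N},\qquad \rho(\nu)=\frac{|\Cov_\nu(\sigma)|}{N}\le1 .
\]
Under $\nu^{\otimes2}$ the overlap has mean $q$ and variance $\rho^2+2N^{-2}\Var_\nu(m\cdot\sigma)$. Hence
\begin{equation}\label{eq:purity}
\rho(\nu)^2\le\nu^{\otimes2}\big((R_{12}-q(\nu))^2\big)\le3\rho(\nu),
\end{equation}
and we regard $\nu$ as a pure state when $\rho(\nu)$ is small. With $m=m(\nu)$ and $q=q(\nu)$, the \emph{TAP error} at site $i$ is
\begin{equation}\label{eq:error}
\begin{split}
\cE_i(\nu)={}&\big|m_i-\tanh\big(\nu(y_i)+h-(\xi'(1)-\xi'(q))m_i\big)\big|\\
&+\big|m_i-\tanh\big(y_i(m)+h-(1-q)\xi''(q)m_i\big)\big| .
\end{split}
\end{equation}
The first line is the form of the equation in \cite{AJ}, and the second is the form in \cite{CT}. They coincide for the SK model. Throughout, $L$ is a constant that depends only on $\xi$ and $h$ and may change from line to line. Further dependence is shown by a subscript.

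Our main result is the following.

\begin{thm}\label{thm:main}
For every $N\geq2$ and $1\le K\le\sqrt N$ there is a random partition $(C_\alpha)$ of $\Sigma_N$ into at most $\lceil e^{6K}\rceil$ sets such that the measures $\mu_\alpha=\mu(\cdot\,|\,C_\alpha)$ satisfy
\begin{align}
\E\sum_\alpha\mu(C_\alpha)\big(\rho(\mu_\alpha)^2+\cE_i(\mu_\alpha)^2\big)&\le\frac LK&&\text{for every }i\le N,\label{eq:main1}\\
\E\sum_\alpha\mu(C_\alpha)\max_{i\le N}\cE_i(\mu_\alpha)^2&\le\frac{L_\eps N^\eps}{K}&&\text{for every }\eps>0.\label{eq:main2}
\end{align}
\end{thm}

With $K$ fixed, \eqref{eq:main1} gives the equation at a fixed site to any prescribed accuracy, using a number of clusters that does not grow with $N$. With $K=\sqrt N$, Markov's inequality gives
\[
\rho(\mu_\alpha)+\max_{i\le N}\cE_i(\mu_\alpha)\le N^{-1/4+\eps}
\]
for all clusters outside a family of expected total Gibbs mass at most $L_\eps N^{-\eps}$.

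The second result shows that, on average over the sites, the equations do not depend on how the pure states are constructed.

\begin{thm}\label{thm:any}
For $0<\eta<1$, let $\mathcal A_\eta$ be the family of all nonempty $A\subset\Sigma_N$ with $\rho(\mu(\cdot|A))\le\eta$. Then
\[
\E\max_{A\in\mathcal A_\eta}\ \frac{\mu(A)}{N}\sum_{i\le N}\cE_i\big(\mu(\cdot|A)\big)^2\le L\Big(\big(\log\tfrac1\eta\big)^{-1/4}+N^{-1/8}\Big).
\]
\end{thm}

In \eqref{eq:error}, as in \cite{TAP,CT}, the Onsager term contains the self-overlap of the state. For the SK model we identify it, which gives \eqref{eq:informal} as written.

\begin{thm}\label{thm:SK}
Consider the SK model with any $\beta>0$ and $h\in\R$. If $K=K_N\to\infty$ and $K\le\sqrt N$, the partition of Theorem \ref{thm:main} satisfies $\E\sum_\alpha\mu(C_\alpha)|q(\mu_\alpha)-q_*|\to0$. In particular, if $K=N^\gamma$ with $0<\gamma\le1/2$ and $m^\alpha=m(\mu_\alpha)$, then
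\[
\E\sum_\alpha\mu(C_\alpha)\max_{i\le N}\Big|m_i^\alpha-\tanh\Big(\frac\beta{\sqrt N}\sum_{j\ne i}g_{ij}m_j^\alpha+h-\beta^2(1-q_*)m_i^\alpha\Big)\Big|\to0 .
\]
\end{thm}

\begin{rem}
In the clusters of \cite{AJ} the overlap concentrates at $q_*$, so by \eqref{eq:purity} Theorem \ref{thm:any} applies to each of them that has macroscopic mass. This recovers the theorem of \cite{AJ} averaged over the sites. It also shows that those clusters satisfy the closed equation, as Chen and Tang expected \cite[Section 2.3]{CT}.
\end{rem}

\begin{rem}
Theorems \ref{thm:main} and \ref{thm:any} use neither the Parisi formula nor ultrametricity. Theorem \ref{thm:SK} uses the Parisi formula and the recent preprints \cite{AL,Lop}. The statements we need are given in Section \ref{sec:SK}.
\end{rem}

\begin{rem}
Our partition uses auxiliary randomness and is not canonical: it may cut one macroscopic state into many pieces. The bound \eqref{eq:main2} is informative only when $K$ grows, and we do not prove all $N$ equations for a bounded number of clusters. We do not claim that the exponent $1/4$ is optimal, or that an exact solution lies near each $m(\mu_\alpha)$.
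\end{rem}

\subsection{Outline of the proof of Theorem \ref{thm:main}}

A cavity computation needs the state on $N-1$ spins to be independent of the local field at the removed site. Clusters read off from the Gibbs measure depend on every local field, and much of the work in \cite{AJ} goes into undoing this dependence. We use a decomposition in which the dependence is explicit. Sample $\sigma$ from $\mu$ and observe $w=t\sigma+\sqrt t\,Z$, where $Z$ is a standard Gaussian vector and $t$ is of order $K/N$. The conditional law of $\sigma$ is the tilt $\mu^w\propto e^{w\cdot\sigma}\mu$, and for a suitable $t$ it has $\rho(\mu^w)=O(K^{-1/2})$.

If $w$ is generated from the system with one spin removed, the joint law of $(H_N,w)$ changes only by a density with bounded moments. So it is enough to add a spin to an arbitrary nonrandom measure. In Section \ref{sec:cavity} we show that the resulting TAP error is $O(\rho+N^{-1/2})$ in every $L^k$ norm. These high moments permit a union bound over the sites in Section \ref{sec:tilts}. The tilt also adds a field of size $\sqrt{K/N}$ at each site, which is why we need $K\le\sqrt N$. In Section \ref{sec:clusters} we turn the mixture of tilts into a partition. Theorems \ref{thm:any} and \ref{thm:SK} are proved in Sections \ref{sec:any} and \ref{sec:SK}.

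The decomposition into tilts is Eldan's stochastic localization \cite{Eld}, in the form given by El Alaoui and Montanari \cite{EM}. It is a Gaussian analogue of the pinning lemma \cite{Mon}. The idea of combining a pinning decomposition with the cavity method comes from the work of Coja-Oghlan and Perkins on belief propagation in sparse factor graphs \cite{COP}. TAP equations for tilted measures have been used at high temperature for sampling \cite{EMS}. Section \ref{sec:clusters} adapts Wyner's soft covering argument \cite{Wyn}.

\section{Spin and local field of a cavity coordinate}\label{sec:cavity}

In this section we add one spin to a nonrandom measure on $\Sigma_{N-1}$ and bound the TAP error at the new site.

Write $\sigma=(s,\tau)$ with $s=\pm1$ and $\tau\in\Sigma_{N-1}$, and put $y=y_1$. Then $H_N(s,\tau)=H'(\tau)+sy(\tau)$, where $H'(\tau)=H_N(0,\tau)$. Computing covariances shows that $H'$ and $y$ are independent and that
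\begin{equation}\label{eq:f}
\E y(\tau^1)y(\tau^2)=f(R_{12}),\qquad f(u)=\frac N2\Big(\xi\big(u+\tfrac1N\big)-\xi\big(u-\tfrac1N\big)\Big).
\end{equation}
In this section $R_{12}=\tau^1\cdot\tau^2/N$. On $[-1,1]$, each derivative of $f$ is bounded uniformly in $N$, and $|f-\xi'|+|f'-\xi''|\le L/N$. By Lemma \ref{lem:phi} we may write $y(x)=g\cdot\phi(x)$, where $g$ is a standard Gaussian vector and $\phi$ is a nonrandom multilinear map. On $\Sigma_{N-1}$, the function $|\phi|^2$ equals the constant $\omega=f(1-1/N)$.

Fix $b\in\R$ and a nonrandom probability measure $\nu'$ on $\Sigma_{N-1}$, and put $\rho'=|\Cov_{\nu'}(\tau)|/N$. The \emph{lift} of $\nu'$ is the probability measure
\begin{equation}\label{eq:lift}
\nu(s,\tau)\propto e^{s(y(\tau)+b)}\nu'(\tau).
\end{equation}
We write $\|X\|_k=(\E|X|^k)^{1/k}$.

\begin{thm}\label{thm:cavity}
For every $k\ge2$,
\begin{equation}\label{eq:cav1}
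\|\cE_1(\nu)\|_k\le L_k\big(\rho'+N^{-1/2}+|b-h|\big).
\end{equation}
Moreover, for every nonrandom map $\chi$ from $\Sigma_{N-1}$ to a Euclidean space,
\begin{equation}\label{eq:cav2}
\|\nu(y\chi)-\nu(y)\nu(\chi)\|_k\le L_k\sqrt{\rho'}\,\max|\chi| .
\end{equation}
\end{thm}

The bound \eqref{eq:cav2} is needed only for Theorem \ref{thm:any}. Until the end of the section, $\gibbs{\cdot}$ denotes integration against products of $\nu'$, and $x=\gibbs{\tau}$, $q'=|x|^2/N$.

\subsection{Overlaps under the cavity measure}

The overlap may fluctuate on the scale $\sqrt{\rho'}$. The next lemma shows that, once functions of a single replica are removed, the fluctuation is only of order $\rho'$. For $\Psi\in C^2([-1,1])$, let $\widehat\Psi(\tau^1,\tau^2)$ be the orthogonal projection of $\Psi(R_{12})$, in $L^2(\nu'\otimes\nu')$, onto the functions that have mean zero in each variable separately.

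\begin{lem}\label{lem:overlap}
We have $\langle\widehat\Psi^2\rangle^{1/2}\le L\|\Psi\|_{C^2}\,\rho'$ and $|\gibbs{\phi}-\phi(x)|\le L(\rho'+N^{-1/2})$.
\end{lem}

\begin{proof}
Let $a(\tau)=x\cdot(\tau-x)/N$, $a_l=a(\tau^l)$ and $c=(\tau^1-x)\cdot(\tau^2-x)/N$. Then $|a|\le2$, $|c|\le4$, and
\begin{equation}\label{eq:ac}
\gibbs{a^2}\le\rho',\qquad\gibbs{c^2}=\rho'^2 .
\end{equation}
For $u,v\in[0,1]$ put
\[
R(u,v)=\frac1N\big(x+u(\tau^1-x)\big)\cdot\big(x+v(\tau^2-x)\big)=q'+ua_1+va_2+uvc\in[-1,1].
\]
The product $P=\partial_uR\,\partial_vR=(a_1+vc)(a_2+uc)$ satisfies $|P|\le|a_1a_2|+8|c|$, so $\gibbs{P^2}\le L\rho'^2$. Integrating $\partial_u\partial_v\Psi(R)=\Psi''(R)P+\Psi'(R)c$ over $[0,1]^2$ shows that
\[
\Psi(R_{12})-\Psi(q'+a_1)-\Psi(q'+a_2)+\Psi(q')
\]
has norm at most $L\|\Psi\|_{C^2}\rho'$ in $L^2(\nu'\otimes\nu')$. The projection annihilates the last three terms, which proves the first claim.

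For the second, let $G(u,v)=\gibbs{f(R(u,v))}$. By \eqref{eq:phi1},
\[
|\gibbs\phi-\phi(x)|^2=G(1,1)-G(1,0)-G(0,1)+G(0,0)+O(1/N).
\]
Averaging over $\tau^1$ gives $\partial_uG(0,v)=0$, and likewise $\partial_vG(u,0)=0$. So $\partial_u\partial_vG$ vanishes on both axes, and the alternating sum is at most $\sup|\partial_u^2\partial_v^2G|$. Finally,
\[
|\partial_u^2\partial_v^2G|=\big|\gibbs{f^{(4)}(R)P^2+4f'''(R)Pc+2f''(R)c^2}\big|\le L\rho'^2 .\qedhere
\]
\end{proof}

\subsection{Gaussian moment bounds}

We use two classical inequalities, valid for $k\geq2$ with constants independent of the dimension. Let $D$ denote differentiation in $g$, and let $T_\theta X(g)=\E_{g'}X(\theta g+\sqrt{1-\theta^2}g')$, where $g'$ is an independent copy of $g$. Nelson's hypercontractive inequality \cite[Theorem 1.4.1]{Nua} states that
\begin{equation}\label{eq:nelson}
\|T_\theta X\|_k\le\|X\|_2\qquad\text{for }\theta=(k-1)^{-1/2}.
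\end{equation}
It holds for vector-valued $X$ because $|T_\theta X|\le T_\theta|X|$. Meyer's inequality for the divergence \cite[Proposition 1.5.4]{Nua} states that a smooth vector field $X=X(g)$ satisfies
\begin{equation}\label{eq:meyer}
\|g\cdot X-\tr DX\|_k\le L_k\big(\|X\|_k+\|DX\|_k\big).
\end{equation}
For $z\in[-1,1]$ define
\[
W_z=\gibbs{e^{zy}},\qquad U_z=N^{-1/2}\gibbs{(\tau-x)e^{zy}},\qquad V_z=\gibbs{(\phi-\gibbs\phi)e^{zy}} .
\]

\begin{lem}\label{lem:hyper}
For $k\ge2$ and $z\in[-1,1]$, each of $U_z$, $DU_z$, $V_z$, $DV_z$ has $L^k$ norm at most $L_k\rho'$. If $\chi$ is nonrandom and $\gibbs\chi=0$, then $\gibbs{\chi e^{zy}}$ and $\gibbs{\chi ye^{zy}}$ have $L^k$ norm at most $L_k\sqrt{\rho'}\max|\chi|$.
\end{lem}

\begin{proof}
Let $z$ be complex with $|z|\le2$, and let $\lambda=\sqrt{k-1}$. Then
\[
e^{zy}=e^{z^2\omega/2}\,T_{1/\lambda}\,e^{\lambda zy-\lambda^2z^2\omega/2}.
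\]
So for any nonrandom vector-valued $\chi$, \eqref{eq:nelson} and \eqref{eq:f} give
\begin{equation}\label{eq:hyper}
\|\gibbs{\chi e^{zy}}\|_k^2\le L\gibbs{\chi(\tau^1)\cdot\chi(\tau^2)\,\Psi(R_{12})},\qquad\Psi=e^{(k-1)|z|^2f}.
\end{equation}

Take $\chi=(\tau-x)/\sqrt N$ or $\chi=\phi-\gibbs\phi$. Then $\chi(\tau^1)\cdot\chi(\tau^2)=\widehat\Theta$, with $\Theta(u)=u$ or $\Theta=f$ respectively. The right side of \eqref{eq:hyper} is $L\langle\widehat\Theta\,\widehat\Psi\rangle$, which is at most $L_k\rho'^2$ by Lemma \ref{lem:overlap}. Next, $D\gibbs{\chi e^{zy}}=z\gibbs{(\chi\otimes\phi)e^{zy}}$. Applying \eqref{eq:hyper} to $\chi\otimes\phi$ only replaces $\Psi$ by $f\Psi$, so the same bound holds for the derivatives.

For a general $\chi$ with $\gibbs\chi=0$, we may replace $\Psi(R_{12})$ by $\widehat\Psi$ in \eqref{eq:hyper}. The right side is then at most $L_k\rho'\max|\chi|^2$, uniformly in $|z|\le2$. Cauchy's integral formula and Minkowski's inequality give the bound for the $z$-derivative $\gibbs{\chi ye^{zy}}$ on $[-1,1]$.
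\end{proof}

\subsection{Proof of Theorem \ref{thm:cavity}}

Write $X\approx X'$ if $\|X-X'\|_k\le L_k(\rho'+N^{-1/2})$ for every $k\geq2$. By H\"older's inequality, this relation survives multiplication by a variable whose moments are all bounded. One such variable is $1/W_z$, since $W_z\ge e^{z\gibbs y}$.

Write $m(\nu)=(m_1,\bar m)$ and $q=q(\nu)$. The first spin equals $s$ with probability
\[
\pi_s=\frac{e^{sb}W_s}{e^bW_1+e^{-b}W_{-1}},
\]
and $\nu(F)=\sum_{s=\pm1}\pi_s\gibbs{F(s,\cdot)e^{sy}}/W_s$ for any function $F$. In particular,
\[
U:=\frac{\bar m-x}{\sqrt N}=\sum_{s=\pm1}\frac{\pi_s}{W_s}U_s .
\]
The gradient of $\log(\pi_{\pm1}/W_{\pm1})$ is $-\nu(s\phi)$, which has norm at most $\sqrt\omega$. Lemma \ref{lem:hyper} therefore gives
\begin{equation}\label{eq:U}
U\approx0,\qquad DU\approx0,\qquad q\approx q'.
\end{equation}

\emph{The spin and the mean local field.} Let $\Delta=\omega-|\gibbs\phi|^2$. By Lemma \ref{lem:overlap}, \eqref{eq:phi1} and \eqref{eq:U}, we have $\Delta\approx\xi'(1)-\xi'(q)$. Direct computation gives
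\[
g\cdot V_z=\gibbs{ye^{zy}}-\gibbs yW_z,\qquad \tr DV_z=z\Delta W_z-z\gibbs\phi\cdot V_z .
\]
By \eqref{eq:meyer} and Lemma \ref{lem:hyper}, uniformly in $z\in[-1,1]$,
\[
\partial_z\log W_z=\frac{\gibbs{ye^{zy}}}{W_z}\approx\gibbs y+z\Delta .
\]
We use this twice, first integrating over $z$ and then averaging over $z=\pm1$ with weights $\pi_{\pm1}$:
\begin{align}
\artanh m_1=b+\frac12\log\frac{W_1}{W_{-1}}&\approx b+\gibbs y,\label{eq:spin}\\
\nu(y)&\approx\gibbs y+(\xi'(1)-\xi'(q))m_1 .\label{eq:field1}
\end{align}

\emph{The local field at the magnetization.} Let $X=\phi(\bar m)-\phi(x)$. By \eqref{eq:phi3}, $|X|\le L|U|$ and $|DX|\le L|DU|$. So \eqref{eq:meyer} and \eqref{eq:U} give
\[
y(\bar m)-y(x)=g\cdot X\approx\tr DX=\sum_j\partial_j\phi(\bar m)\cdot D\bar m_j .
\]
From \eqref{eq:lift}, $D\bar m_j=\nu\big((\tau_j-\bar m_j)s\phi(\tau)\big)$. Put $\kappa(u)=(1-u)\xi''(u)$. Then \eqref{eq:phi2} yields
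\[
\tr DX=\nu\big(s\,\kappa(\bar m\cdot\tau/N)\big)+O(1/N).
\]
With $a$ as in \eqref{eq:ac}, we have $|\bar m\cdot\tau/N-q'-a(\tau)|\le|U|$. By Taylor's formula,
\[
|\tr DX-\kappa(q')m_1|\le L\big(|U|+|\nu(sa)|+\nu(a^2)+1/N\big).
\]
Here $|\nu(sa)|\le\sum_s|U_s|/W_s\approx0$. Also $\nu(a^2)\le\sum_s\gibbs{a^2e^{sy}}/W_s\approx0$, by Minkowski's inequality and \eqref{eq:ac}. Finally, $y(x)-\gibbs y$ is a centered Gaussian with standard deviation $|\phi(x)-\gibbs\phi|$, so $y(x)\approx\gibbs y$ by Lemma \ref{lem:overlap}. Altogether,
\begin{equation}\label{eq:field2}
y(\bar m)\approx\gibbs y+(1-q)\xi''(q)m_1 .
\end{equation}

Use \eqref{eq:spin} to eliminate $\gibbs y$ from \eqref{eq:field1} and \eqref{eq:field2}. Since $\tanh$ is $1$-Lipschitz, \eqref{eq:cav1} follows. For \eqref{eq:cav2} we may assume $\gibbs\chi=0$. The second part of Lemma \ref{lem:hyper} then bounds $\nu(\chi)$ and $\nu(y\chi)$, while $\nu(y)$ has bounded moments by \eqref{eq:field1}.\qed

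\section{Stability of random tilts under lifts}\label{sec:tilts}

We now transfer Theorem \ref{thm:cavity} to every coordinate of a randomly tilted Gibbs measure. For a probability measure $\nu$ on a hypercube and a vector $w$, let
\[
\nu^w(\sigma)=\ell_\nu(w,\sigma)\nu(\sigma),\qquad \ell_\nu(w,\sigma)=\frac{e^{w\cdot\sigma}}{\nu(e^{w\cdot\sigma})}.
\]
Let $P_{\nu,t}$ be the law of $w=t\sigma+\sqrt t\,Z$, where $\sigma\sim\nu$ and $Z$ is an independent standard Gaussian vector. Let $\gamma_t$ be the law of $\sqrt t\,Z$. On $\Sigma_N$,
\begin{equation}\label{eq:density}
\frac{dP_{\nu,t}}{d\gamma_t}(w)=e^{-Nt/2}\nu(e^{w\cdot\sigma}).
\end{equation}
The conditional law of $\sigma$ given $w$ is $\nu^w$, so $\nu=\int\nu^w\,dP_{\nu,t}(w)$.

Let $\Omega_N$ be the event of Lemma \ref{lem:regular}. On it, $\nabla H_N$ is $L$-Lipschitz and bounded by $L\sqrt N$, and the atoms of $\mu$ are exponentially small. Put $\tilde\rho(\nu)=|\Cov_\nu(\nabla H_N(\sigma))|/N$.

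\begin{thm}\label{thm:tilts}
For $1\le K\le\sqrt N$ there is a nonrandom $t\in[K/(2N),K/N]$ with the following property. If $w$ has law $P_{\mu,t}$ given $H_N$, then for all $i\le N$ and $\eps>0$,
\begin{gather}
\E\rho(\mu^w)^2\le\frac2K,\qquad\E\cE_i(\mu^w)^2\le\frac LK,\qquad\E\max_{i\le N}\cE_i(\mu^w)^2\le\frac{L_\eps N^\eps}K,\label{eq:tilts1}\\
\E\one_{\Omega_N}\tilde\rho(\mu^w)^2\le LK^{-1/2}.\label{eq:tilts2}
\end{gather}
\end{thm}

We first record two facts about tilts. The first is the basic identity of stochastic localization \cite{Eld,EM}.

\begin{lem}\label{lem:SL}
For every probability measure $\nu$ on $\Sigma_N$, every $t>0$ and every $\sigma\in\Sigma_N$,
\[
\frac d{dt}\int q(\nu^w)\,dP_{\nu,t}=N\int\rho(\nu^w)^2\,dP_{\nu,t},\qquad\int\ell_\nu(w,\sigma)^2\,dP_{\nu,t}\le e^{4Nt}.
\]
\end{lem}

\begin{proof}
Let $w_t=t\sigma^0+B_t$, where $\sigma^0\sim\nu$ and $B$ is an independent Brownian motion. Given the path of $w$ up to time $t$, the law of $\sigma^0$ is $\nu^{w_t}$. So $m(\nu^{w_t})$ is a bounded martingale. The Jacobian of $w\mapsto m(\nu^w)$ is $\Cov_{\nu^w}(\sigma)$, so the quadratic variation of this martingale grows at rate $N^2\rho(\nu^{w_t})^2$. This proves the identity. By \eqref{eq:density} and the bound $\nu(e^{w\cdot\sigma})\ge e^{w\cdot m(\nu)}$, the last integral in the lemma is at most
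\[
e^{-Nt/2}\int e^{w\cdot(2\sigma-m(\nu))}\,d\gamma_t\le e^{-Nt/2+9Nt/2}.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:tilts}}]
Integrate the identity of Lemma \ref{lem:SL} for $\nu=\mu$ over $[K/(2N),K/N]$ and take expectations. Since $0\le q\le1$, some $t$ in this interval satisfies $\E\rho(\mu^w)^2\le2/K$. Fix it, and note that both $t$ and $1/N$ are at most $1/K$. By symmetry it is enough to study the first site.

\emph{Change of measure.} Let $\mu'$ be the probability measure on $\Sigma_{N-1}$ proportional to $\exp(H'(\tau)+h\sum_j\tau_j)$, and write $w=(w_1,w')$. Then $\nu:=\mu^w$ is exactly the lift \eqref{eq:lift} of $\nu'=(\mu')^{w'}$ with $b=h+w_1$.

Let $\prob$ be the law of $(H',y,w)$. Let $\Q$ be the law under which $(H',w')$, $y$ and $w_1$ are independent, $H'$ and $y$ have their original laws, $w'$ has law $P_{\mu',t}$ given $H'$, and $w_1\sim\mathcal N(0,t)$. Since
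\[
\mu(e^{w\cdot\sigma})=\mu'(e^{w'\cdot\tau})\,\frac{\nu'(\cosh(y+b))}{\mu'(\cosh(y+h))},
\]
formula \eqref{eq:density} in dimensions $N$ and $N-1$ gives
\[
\Lambda:=\frac{d\prob}{d\Q}=e^{-t/2}\,\frac{Y}{Y_0},\qquad Y=\nu'(\cosh(y+b)),\quad Y_0=\mu'(\cosh(y+h)).
\]
Let $\cF$ be the $\sigma$-field generated by $(H',w')$. It determines $\mu'$, $\nu'$ and $\rho'$. We have $Y,Y_0\ge1$, and by Jensen's inequality all their moments under $\Q(\cdot|\cF)$ are bounded by constants. The same is then true of $\Lambda$ and $1/\Lambda$. Applying Theorem \ref{thm:cavity} given $\cF$ and $w_1$, and then integrating in $w_1$, we get
\begin{equation}\label{eq:condmom}
\E_\Q\big[\cE_1(\nu)^k\,\big|\,\cF\big]\le L_k(\rho'+K^{-1/2})^k .
\end{equation}

\emph{Purity passes to the cavity measure.} The law of $\tau$ under $\nu$ is $\cosh(y+b)\nu'/Y$, which is at least $\nu'/Y$. So $\Var_{\nu'}(F)\le Y\Var_\nu(F)$ for every function $F$ of $\tau$, and hence $\Cov_{\nu'}(\tau)\preceq Y\Cov_\nu(\tau)$. The Hilbert--Schmidt norm is monotone on positive semidefinite matrices, so
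\begin{equation}\label{eq:rhorho}
\rho'\le Y\rho(\nu).
\end{equation}
By Jensen's inequality, $\E_\Q[\Lambda Y^{-2}|\cF]\ge1/\E_\Q[Y^2/\Lambda\,|\cF]\ge1/L$. Therefore
\begin{equation}\label{eq:rhoQ}
\E_\Q\rho'^2\le L\,\E_\Q\Lambda Y^{-2}\rho'^2\le L\,\E\rho(\nu)^2\le L/K .
\end{equation}

\emph{Proof of \eqref{eq:tilts1}.} The conditional Cauchy--Schwarz inequality, \eqref{eq:condmom} and \eqref{eq:rhoQ} give $\E\cE_1(\nu)^2=\E_\Q\Lambda\cE_1(\nu)^2\le L/K$. By \eqref{eq:rhorho} and \eqref{eq:condmom},
\[
\E\Big(\frac{\cE_1(\nu)}{\rho(\nu)+K^{-1/2}}\Big)^k\le\E_\Q\,\Lambda Y^k\Big(\frac{\cE_1(\nu)}{\rho'+K^{-1/2}}\Big)^k\le L_k .
\]
The denominator on the left is the same for all sites. By Markov's inequality and a union bound, $\max_i\cE_i(\nu)\le N^{\eps/2}(\rho(\nu)+K^{-1/2})$ outside an event of probability at most $L_kN^{1-k\eps/2}$. Take $k\ge4/\eps$ and use $\cE_i\le4$ on that event. This gives the last bound in \eqref{eq:tilts1}.

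\emph{Proof of \eqref{eq:tilts2}.} By symmetry, the left side equals $N^{-1}\E\one_{\Omega_N}|\Cov_\nu(y,\nabla H_N)|^2$. Split the gradient as
\[
\nabla H_N(s,\tau)=(0,\nabla H'(\tau))+(y(\tau),s\nabla y(\tau)).
\]
The event $\Omega_N$ is contained in the $\cF$-measurable event $\{\max|\nabla H'|\le L\sqrt N\}$. So \eqref{eq:cav2} with $\chi=\nabla H'$, and the conditional Cauchy--Schwarz inequality, show that the first vector contributes at most $L\E_\Q\rho'\le LK^{-1/2}$. On $\Omega_N$ we have $|\nabla y|\le L$, so the covariance of $y$ with the second vector has norm at most $\nu(y^2)+L$. Since $\nu(y^2)\le\nu'(y^2\cosh(y+b))$ has bounded moments, the second vector contributes at most $L/N$.
\end{proof}

\section{TAP equations for all coordinates}\label{sec:clusters}

It remains to replace the tilts by conditional measures on disjoint sets. Fix $K$ and $t$ as in Theorem \ref{thm:tilts}, and let $M=\lceil e^{6K}\rceil$. Given $H_N$, draw $w^1,\dots,w^M$ independently from $P_{\mu,t}$. Then, independently for each $\sigma\in\Sigma_N$, put $\sigma$ into $C_\alpha$ with probability
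\[
\frac{\ell_\mu(w^\alpha,\sigma)}{M\,S(\sigma)},\qquad\text{where }S(\sigma)=\frac1M\sum_{\alpha\le M}\ell_\mu(w^\alpha,\sigma).
\]
This is the partition of Theorem \ref{thm:main}. Empty clusters are left out of sums weighted by $\mu(C_\alpha)$.

\subsection{Comparison of clusters and tilts}

Let $F(\sigma)=N^{-1/2}(\sigma,\nabla H_N(\sigma))$ and $\cE=(\cE_1,\dots,\cE_N)$. On $\Omega_N$ we have $|F|\le L$. Since $\tanh$ and $\nabla H_N$ are Lipschitz, \eqref{eq:error} shows that on $\Omega_N$ any two probability measures satisfy
\begin{equation}\label{eq:lip}
|q(\nu)-q(\tilde\nu)|+N^{-1/2}|\cE(\nu)-\cE(\tilde\nu)|\le L|\nu(F)-\tilde\nu(F)| .
\end{equation}
Similarly $|\rho(\nu)-\rho(\tilde\nu)|\le2d(\nu,\tilde\nu)$, where
\[
d(\nu,\tilde\nu)=|\nu(F)-\tilde\nu(F)|+N^{-1}|\nu(\sigma\otimes\sigma)-\tilde\nu(\sigma\otimes\sigma)| .
\]

\begin{lem}\label{lem:round}
Let $G(\nu)\in[0,16]$ be a function of $\nu$ and $H_N$. Suppose that on $\Omega_N$ it is $\lambda$-Lipschitz with respect to $d$. Then
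\[
\E\sum_\alpha\mu(C_\alpha)G(\mu_\alpha)\le\E G(\mu^w)+L(1+\lambda)e^{-K}.
\]
\end{lem}

\begin{proof}
The complement of $\Omega_N$ contributes at most $16e^{-N}$. Fix $H_N$ in $\Omega_N$, and let $\E'$ be expectation in the remaining randomness. We claim that every vector-valued function $\chi$ on $\Sigma_N$ with $|\chi|\le1$ satisfies
\begin{equation}\label{eq:round}
\E'\sum_{\alpha\le M}\Big|\mu(\chi\one_{C_\alpha})-\frac1M\mu^{w^\alpha}(\chi)\Big|\le Le^{-K}.
\end{equation}
Given $w^1,\dots,w^M$, the mean of $\mu(\chi\one_{C_\alpha})$ is $M^{-1}\mu^{w^\alpha}(\chi/S)$. Its variances, summed over $\alpha$, are at most $\sum_\sigma\mu(\sigma)^2\le e^{-N/L}$. By the Cauchy--Schwarz inequality, replacing $\mu(\chi\one_{C_\alpha})$ by its mean changes the left side of \eqref{eq:round} by at most $(Me^{-N/L})^{1/2}$. This is at most $Le^{-K}$, because $K\le\sqrt N$. The sum that remains is at most
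\[
\frac1M\sum_\alpha\mu^{w^\alpha}\big(|1/S-1|\big)=\mu(|1-S|).
\]
For each $\sigma$, the variable $S(\sigma)$ has mean $1$, and by Lemma \ref{lem:SL} its variance is at most $e^{4K}/M\le e^{-2K}$. This proves \eqref{eq:round}.

Taking $\chi=1$ gives $\E'\sum_\alpha|\mu(C_\alpha)-1/M|\le Le^{-K}$. Combining this with \eqref{eq:round} for $\chi=F/L$ and $\chi=\sigma\otimes\sigma/N$ gives $\E'\sum_\alpha\mu(C_\alpha)d(\mu_\alpha,\mu^{w^\alpha})\le Le^{-K}$. The lemma follows, since
\[
\sum_\alpha\mu(C_\alpha)G(\mu_\alpha)\le\frac1M\sum_\alpha G(\mu^{w^\alpha})+16\sum_\alpha\Big|\mu(C_\alpha)-\frac1M\Big|+\lambda\sum_\alpha\mu(C_\alpha)d(\mu_\alpha,\mu^{w^\alpha}).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Lemma \ref{lem:round} applies to $G=\rho^2$ and to $G=|\cE|^2/N$ with $\lambda=L$. The construction is invariant in law under permutations of the sites, so $\E\sum_\alpha\mu(C_\alpha)\cE_i(\mu_\alpha)^2$ does not depend on $i$. Thus \eqref{eq:main1} follows from \eqref{eq:tilts1}.

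The bound \eqref{eq:main2} is trivial if $K\le N^\eps$. Otherwise, apply Lemma \ref{lem:round} to $G=\max_i\cE_i^2$, for which \eqref{eq:lip} allows $\lambda=L\sqrt N$. Since $\sqrt Ne^{-K}\le L_\eps/K$ for $K\ge N^\eps$, the claim again follows from \eqref{eq:tilts1}.\qed

\section{TAP equations for an arbitrary pure state}\label{sec:any}

We compare a given pure state with the tilts of $\mu$ that charge it. A weak observation hardly moves a pure state, and conditioning hardly moves a pure tilt.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:any}}]
Let $K=\min\{\frac18\log\frac1\eta,\sqrt N\}$. We may assume $K\ge1$, as the claim is otherwise trivial. Take $t$ from Theorem \ref{thm:tilts}. We work on $\Omega_N$, whose complement contributes at most $16e^{-N}$.

Let $A\in\mathcal A_\eta$ and $\nu=\mu(\cdot|A)$. Then $\nu^w=\mu^w(\cdot|A)$, and by \eqref{eq:density},
\begin{equation}\label{eq:PA}
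\mu(A)\,dP_{\nu,t}=\mu^w(A)\,dP_{\mu,t}.
\end{equation}
By \eqref{eq:lip} and $|F|\le L$, for every $w$,
\begin{equation}\label{eq:three}
\frac{|\cE(\nu)|^2}N\le L\Big(\frac{|\cE(\mu^w)|^2}N+|\nu^w(F)-\mu^w(F)|^2+|\nu^w(F)-\nu(F)|\Big).
\end{equation}

For a real function $\psi$, Jensen's inequality gives $\mu^w(A)(\nu^w(\psi)-\mu^w(\psi))^2\le\Var_{\mu^w}(\psi)$. Applying this to linear functionals of $\sigma$ and of $\nabla H_N(\sigma)$ yields
\[
\mu^w(A)|\nu^w(F)-\mu^w(F)|^2\le\rho(\mu^w)+\tilde\rho(\mu^w).
\]
For the last term in \eqref{eq:three}, let $\chi=F-\nu(F)$. By \eqref{eq:density} and the Cauchy--Schwarz inequality,
\[
\Big(\int|\nu^w(\chi)|\,dP_{\nu,t}\Big)^2\le e^{-Nt}\int|\nu(\chi e^{w\cdot\sigma})|^2\,d\gamma_t=\nu^{\otimes2}\big(\chi(\sigma^1)\cdot\chi(\sigma^2)\,e^{NtR_{12}}\big).
\]
Since $\nu(\chi)=0$, we may subtract $e^{Ntq(\nu)}$ from the exponential. By \eqref{eq:purity}, the right side is then at most $LKe^K\sqrt\eta\le L\eta^{1/4}$.

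Now integrate \eqref{eq:three} against the measure \eqref{eq:PA}:
\[
\frac{\mu(A)}N|\cE(\nu)|^2\le L\int\Big(\frac{|\cE(\mu^w)|^2}N+\rho(\mu^w)+\tilde\rho(\mu^w)\Big)dP_{\mu,t}+L\eta^{1/8}.
\]
The right side does not depend on $A$. By Theorem \ref{thm:tilts}, its expectation on $\Omega_N$ is at most $L(K^{-1/4}+\eta^{1/8})\le LK^{-1/4}$.
\end{proof}

\section{Convergence of the self-overlap in the SK model}\label{sec:SK}

In this section $\xi(t)=\beta^2t^2/2$. By symmetry we assume $h\ge0$. The main step is to show that overlaps above $q_*$ are exponentially unlikely, so that they remain unlikely after tilting.

\subsection{Known results on the Parisi measure}

Let $\zeta$ be the Parisi measure, and write $\zeta(s)=\zeta([0,s])$. Let $\Phi$ and $X$ solve
\begin{align*}
\partial_s\Phi&=-\frac{\beta^2}2\big(\partial_x^2\Phi+\zeta(s)(\partial_x\Phi)^2\big),&\Phi(1,x)&=\log2\cosh x,\\
dX_s&=\beta^2\zeta(s)\partial_x\Phi(s,X_s)\,ds+\beta\,dB_s,&X_0&=h,
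\end{align*}
and set $\Gamma(s)=\E(\partial_x\Phi(s,X_s))^2$. The function $\Phi(s,\cdot)$ is even and convex. For $s\ge q_*$ we have $\Phi(s,x)=\log2\cosh x+\beta^2(1-s)/2$. So by It\^o's formula $\Gamma$ is smooth on $[q_*,1]$, and there $\Gamma(s)=\E\tanh^2X_s<1$ and $\Gamma'(s)=\beta^2\E\cosh^{-4}X_s$. We use the following results.

\begin{enumerate}
\item[(a)] The Parisi formula \cite{Tal06}. The expected free energy per spin converges to $\cP=\Phi(0,h)-\frac{\beta^2}2\int_0^1s\zeta(s)\,ds$.

\item[(b)] The optimality conditions \cite[Proposition 1]{Chen}. We have $\Gamma(q_*)=q_*$ and $\Gamma'(q_*)\le1$. In particular $q_*<1$, and $q_*>0$ if $h>0$.

\item[(c)] The Guerra--Talagrand bound \cite[Section 15.7]{TalII}, \cite{Chen}. If $u\ge q_*$ is a possible value of $R_{12}$ and $\lambda\in\R$, then
\[
\frac1N\E\log\sum_{R_{12}=u}e^{H_N(\sigma^1)+H_N(\sigma^2)+h\sum_i(\sigma^1_i+\sigma^2_i)}\le\Psi_\lambda(0,h)-\lambda u-\beta^2\int_0^1s\zeta(s)\,ds .
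\]
Here $\Psi_\lambda$ solves on $[0,u]$ the equation for $\Phi$, with $\zeta(s)/2$ in place of $\zeta(s)$ and with $\Psi_\lambda(u,x)=\log(2e^\lambda\cosh2x+2e^{-\lambda})+\beta^2(1-u)$.

\item[(d)] Lopatto's inequality \cite[Lemma 2.1 and Theorem 2.3, with $m_0=1$]{Lop}. Let $h>0$ and $s\in(q_*,1)$. If $\Gamma(s)\le s\Gamma'(s)$ and $\Gamma''(s)=0$, then $\Gamma'''(s)>0$.

\item[(e)] The theorem of Aronow and Lopatto \cite[Theorem 1.2]{AL}. Under $\E\mu^{\otimes\infty}$, the array $(R_{ll'})_{l<l'}$ converges in law to $(v^l\cdot v^{l'})_{l<l'}$, where the $v^l$ are independent samples from a random probability measure on $\{v\in\ell^2:|v|^2=q_*\}$.
\end{enumerate}

\subsection{Overlaps above $q_*$}

\begin{lem}\label{lem:Gamma}
We have $\Gamma(s)<s$ for all $s\in(q_*,1]$.
\end{lem}

\begin{proof}
Suppose first that $h=0$. By Girsanov's theorem and It\^o's formula, for $s\ge q_*$ the law of $X$ on $[0,s]$ has density $\exp(\Phi(s,\beta B_s)-\int\Phi(r,\beta B_r)\,\zeta(dr))$ with respect to the law of $\beta B$. Hence, with $Z$ a standard Gaussian,
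\begin{gather*}
\Gamma'(s)=2\beta^2e^{\beta^2(1-s)/2}\,\E J\big(\beta\sqrt{s-q_*}\,Z\big),\\
J(x)=\E\Big[\cosh^{-3}(\beta B_{q_*}+x)\exp\Big(-\int\Phi(r,\beta B_r)\,\zeta(dr)\Big)\Big].
\end{gather*}
The function $J$ is even. It is log-concave by Pr\'ekopa's theorem that marginals of log-concave functions are log-concave \cite{Pre}, applied to Riemann sums for the $\zeta$-integral. So $J$ is nonincreasing in $|x|$, and $\Gamma'$ is strictly decreasing on $[q_*,1]$. The claim follows from (b).

For $h>0$ we follow the argument by which \cite{Lop} excludes gaps in the support. Suppose the claim fails. Since $\Gamma(q_*)=q_*$ and $\Gamma(1)<1$, the ratio $\Gamma(s)/s$ attains its maximum over $[q_*,1]$ at an interior point $s_1$. Let $I(s)=\Gamma(s)-s\Gamma'(s)$, so that $(\Gamma/s)'=-I/s^2$. Then
\[
I(q_*)\ge0,\qquad I(s_1)=0,\qquad\int_{q_*}^{s_1}I(s)s^{-2}\,ds\le0 .
\]
So $I$ attains its minimum over $[q_*,s_1]$ at an interior point $s_2$, and $I(s_2)\le0$. As $I'=-s\Gamma''$, we get $\Gamma''(s_2)=0$ and $\Gamma'''(s_2)\le0$. This contradicts (d).
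\end{proof}

The next lemma follows by Talagrand's choice of the Lagrange multiplier in (c).

\begin{lem}\label{lem:exp}
For every $\delta>0$, we have $\E\mu^{\otimes2}(R_{12}\ge q_*+\delta)\le L_\delta e^{-N/L_\delta}$.
\end{lem}

\begin{proof}
Fix $u\geq q_*+\delta$ and put $G=\Psi_\lambda-2\Phi$ on $[0,u]$. Then $e^{G(u,x)}=\cosh\lambda+\tanh^2x\,\sinh\lambda$. Let $\mathcal L$ be the generator of $X$. Subtracting the equations for $\Psi_\lambda$ and $2\Phi$ gives
\[
(\partial_s+\mathcal L)e^G=\frac{\beta^2}2\Big(1-\frac{\zeta(s)}2\Big)(\partial_xG)^2e^G\ge0 .
\]
So $e^{G(s,X_s)}$ is a bounded submartingale. With Hoeffding's lemma, this gives
\[
e^{G(0,h)}\le\cosh\lambda+\Gamma(u)\sinh\lambda\le e^{\lambda\Gamma(u)+\lambda^2/2}.
\]
For $\lambda=u-\Gamma(u)$, the bound in (c) is therefore at most $2\cP-(u-\Gamma(u))^2/2$. By Lemma \ref{lem:Gamma}, $u-\Gamma(u)$ is bounded away from zero on $[q_*+\delta,1]$. The claim now follows from (a), Gaussian concentration of the constrained and unconstrained free energies, and a union bound over the at most $N+1$ values of $u$.
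\end{proof}

\subsection{Proof of Theorem \ref{thm:SK}}

By Lemma \ref{lem:round} with $G=|q-q_*|$, and by \eqref{eq:main2} with $\eps<\gamma$, it is enough to show that $q(\mu^w)\to q_*$ in probability.

For $\delta>0$ we have $q(\mu^w)\le q_*+\delta+(\mu^w)^{\otimes2}(R_{12}\ge q_*+\delta)$. By Lemma \ref{lem:SL} and the Cauchy--Schwarz inequality, $\int\ell_\mu(w,\sigma^1)\ell_\mu(w,\sigma^2)\,dP_{\mu,t}\le e^{4K}$. So by Lemma \ref{lem:exp},
\[
\E(\mu^w)^{\otimes2}(R_{12}\ge q_*+\delta)\le L_\delta e^{4\sqrt N-N/L_\delta}\to0 .
\]
Thus $q(\mu^w)\le q_*+o(1)$, where $o(1)$ denotes a term tending to zero in probability.

For the lower bound, let $(\sigma^l,w^l)_{l\ge0}$ be independent given $H_N$, with $w^l\sim P_{\mu,t}$ and $\sigma^l\sim\mu^{w^l}$. Then the $\sigma^l$ are independent samples from $\mu$. Put $m^l=m(\mu^{w^l})$ and $q^l=q(\mu^{w^l})$. For $l\geq1$,
\[
R_{0l}-\frac{m^0\cdot m^l}N=\frac{(\sigma^0-m^0)\cdot\sigma^l}N+\frac{m^0\cdot(\sigma^l-m^l)}N .
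\]
Each term on the right has second moment at most $\E\rho(\mu^w)\le\sqrt{2/K}\to0$. Hence
\begin{equation}\label{eq:lower}
R_{0l}\le\frac{q^0+q^l}2+o(1)\le\frac{q^0+q_*}2+o(1).
\end{equation}
In (e), the sample $v^0$ lies almost surely in the support of the random measure, so $\sup_{l\ge1}v^0\cdot v^l=q_*$. Given $\delta>0$, there is therefore an $n$ such that
\[
\liminf_{N\to\infty}\prob\Big(\max_{1\le l\le n}R_{0l}>q_*-\delta\Big)\ge1-\delta .
\]
With \eqref{eq:lower}, this gives $\liminf_N\prob(q^0\ge q_*-3\delta)\ge1-\delta$. Since $\delta$ is arbitrary, the proof is complete.\qed

\appendix
\section{Appendix}

\subsection{Fourier representation of the local field}

Write $x^S=\prod_{j\in S}x_j$. On a hypercube of dimension at most $N$, the function $(\tau^1\cdot\tau^2/N)^p$ is a linear combination of the products $(\tau^1)^S(\tau^2)^S$ with $|S|\le p$. Its coefficients are nonnegative, depend only on $|S|$, and sum to at most one. Both lemmas below rest on this observation.

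\begin{lem}\label{lem:phi}
There is a multilinear map $\phi$ from $[-1,1]^{N-1}$ to a Euclidean space such that $y$ has the law of $g\cdot\phi$, with $g$ a standard Gaussian vector. For $x,x'\in[-1,1]^{N-1}$, $\tau\in\Sigma_{N-1}$ and $v\in\R^{N-1}$,
\begin{align}
\big|\phi(x)\cdot\phi(x')-f(x\cdot x'/N)\big|&\le L/N,\label{eq:phi1}\\
\big|\partial_j\phi(x)\cdot\phi(\tau)-N^{-1}\tau_jf'(x\cdot\tau/N)\big|&\le L/N^2,\label{eq:phi2}\\
\Big|\sum_jv_j\partial_j\phi(x)\Big|&\le L|v|/\sqrt N.\label{eq:phi3}
\end{align}
\end{lem}

\begin{proof}
The function $f$ in \eqref{eq:f} has nonnegative Taylor coefficients. So $f(\tau^1\cdot\tau^2/N)=\sum_Sa_S^2(\tau^1)^S(\tau^2)^S$, where $a_S$ depends only on $|S|$ and $\sum_Sa_S^2|S|^2\le f'(1)+f''(1)\le L$. Put $\phi(x)=(a_Sx^S)_S$. The processes $g\cdot\phi$ and $y$ are multilinear and have the same covariance on $\Sigma_{N-1}$, so they have the same law.

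Let $X$ and $X'$ be independent vectors with independent $\pm1$ coordinates and with means $x$ and $x'$. By multilinearity, $\phi(x)\cdot\phi(x')=\E f(X\cdot X'/N)$. The argument of $f$ has mean $x\cdot x'/N$ and variance at most $1/N$, so Taylor's formula gives \eqref{eq:phi1}. Likewise,
\[
\partial_j\phi(x)\cdot\phi(\tau)=\frac12\E\big[f(T+\tau_j/N)-f(T-\tau_j/N)\big],\qquad T=\frac1N\sum_{l\ne j}X_l\tau_l .
\]
Here $|\E T-x\cdot\tau/N|\le1/N$ and $\Var T\le1/N$, which gives \eqref{eq:phi2}. Finally, by the Cauchy--Schwarz inequality and symmetry,
\[
\Big|\sum_jv_j\partial_j\phi(x)\Big|^2\le\sum_Sa_S^2|S|\sum_{j\in S}v_j^2=\frac{|v|^2}{N-1}\sum_Sa_S^2|S|^2 .\qedhere
\]
\end{proof}

\subsection{Regularity of the Hamiltonian}

\begin{lem}\label{lem:regular}
There is a constant $L$ such that the event $\Omega_N$ on which
\[
\sup_{x\in[-1,1]^N}\|\nabla^2H_N(x)\|_{\mathrm{op}}\le L,\qquad\sup_{x\in[-1,1]^N}|\nabla H_N(x)|\le L\sqrt N,\qquad\max_\sigma\mu(\sigma)\le e^{-N/L}
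\]
has probability at least $1-e^{-N}$.
\end{lem}

\begin{proof}
As above, $H_N(x)=\sum_Sb_Sg_Sx^S$ in law, where the $g_S$ are independent standard Gaussians, $b_S$ depends only on $|S|$, and $\sum_Sb_S^2|S|^4\le N\sum_p\beta_p^2p^4$. For unit vectors $u,v$ and $x\in\Sigma_N$,
\[
\Var\big(u\cdot\nabla^2H_N(x)v\big)\le\sum_Sb_S^2|S|^2\sum_{j,l\in S,\ j\ne l}u_j^2v_l^2\le\frac{\sum_Sb_S^2|S|^4}{N(N-1)}\le\frac LN .
\]
The Hessian is affine in each coordinate, so its operator norm is largest at a point of $\Sigma_N$. Take a union bound over $x\in\Sigma_N$ and over $u,v$ in a $1/4$-net of the sphere with at most $9^N$ points. For $L$ large, this gives the first bound with probability at least $1-e^{-N}/2$. Since $\Var(u\cdot\nabla H_N(0))\le L$, the same net gives $|\nabla H_N(0)|\le L\sqrt N$ with probability at least $1-e^{-N}/2$. The second bound follows from these two.

For the third, fix $\sigma$ and $0<\delta<1/2$. The product measure with mean $(1-2\delta)\sigma$ has entropy at least $N\delta\log(1/\delta)$. The mean of $H_N$ under it is $H_N((1-2\delta)\sigma)\ge H_N(\sigma)-L\delta N$. The Gibbs variational principle then gives $\log\mu(\sigma)\le N\delta(L-\log(1/\delta))$, and it suffices to take $\delta$ to be a small constant.
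\end{proof}

\end{document}
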